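\documentclass{article}
\usepackage{times, amsmath, amsthm, amssymb}
\theoremstyle{definition}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Unramified optimal recursive towers and\\ Elkies' modularity conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $r \geq 4$ be a prime power and let $\alpha \neq \beta$ be elements of $\F_r \setminus \{0,1\}$. It is shown that the recursion
$$x_{i-1}x_i = \alpha\, u_i^{r+1}, \qquad (1-x_{i-1})(1-x_i) = \beta\,(1-u_i)^{r+1}$$
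defines a tower of curves over $\F_{r^2}$ which attains the Drinfeld--Vl\u{a}du\c{t} bound. The first step is tamely ramified and all later steps are unramified. The tower is proven not to be commensurable with any tower of elliptic, Shimura or Drinfeld modular curves. This disproves Elkies' conjecture that every optimal recursive tower is of one of these three kinds.
\end{abstract}

\tableofcontents

\section{Introduction}

A basic problem about curves over a finite field $\F_q$ is to construct curves of large genus $g$ with as many rational points as possible. Drinfeld and Vl\u{a}du\c{t} \cite{DV} showed that there are at most $(\sqrt q -1+o(1))g$ points, and a tower of curves reaching this bound is called optimal. When $q$ is a square, optimal towers are supplied by modular curves (\cite{Ih}, \cite{TVZ}). For applications to codes one also wants equations, and these usually come from iterating a single correspondence. This paper gives a new recursion of this kind for every square $q \geq 16$.

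The first optimal recursive towers were found by Garcia and Stichtenoth (\cite{GS1}, \cite{GS2}). They exist for every square $q$ and are wildly ramified. Elkies (\cite{El1}, \cite{El2}) explained why towers of elliptic, Shimura and Drinfeld modular curves are recursive, and he identified the known examples with such towers. He conjectured in \cite{El1} that every optimal recursive tower belongs to one of these three families; see also \cite{Li}. Optimal towers found later by computer search were again shown to be modular \cite{LMS}.

Explicit optimal towers without wild ramification have been much harder to find. Tame examples over $\F_{p^2}$ come from elliptic modular curves (\cite{El1}, \cite{GSR}). Elkies' equations for Shimura curves give unramified examples over certain fields $\F_{p^2}$, $\F_{p^4}$ and $\F_{p^6}$. To reach $\F_{p^{2f}}$ in this way, one needs equations for Shimura curves over a totally real field of degree at least $f$. To the author's knowledge, no explicit tame optimal tower was known for general $f$. The results of this paper are the following.

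\medskip
\noindent\textbf{Theorems \ref{mainthm} and \ref{nonmod}.} Let $r \geq 4$ be a prime power, let $q=r^2$, and let $\alpha,\beta \in \F_r\setminus\{0,1\}$ be distinct. For $n \geq 1$, let $C_n$ be the smooth projective model of the curve
\begin{equation}\label{rec}
x_{i-1}x_i = \alpha\, u_i^{r+1}, \qquad (1-x_{i-1})(1-x_i) = \beta\,(1-u_i)^{r+1} \qquad (1 \leq i \leq n),
\end{equation}
where the components on which $x_{i+1}=x_{i-1}$ for some $i$ are discarded.
\begin{enumerate}
\item $C_n$ is geometrically irreducible, $C_{n+1} \to C_n$ is \'etale of degree $r$, and
$$g(C_n) = (r-1)r^{n-1}+1, \qquad \#C_n(\F_q) \geq (r-1)^2r^{n-1}.$$
In particular $(C_n)$ is an optimal recursive tower.
\item The tower $(C_n)$ is not commensurable with any tower of elliptic, Shimura or Drinfeld modular curves.
\end{enumerate}

The equations have a classical shape. For the excluded values $r=3$ and $\alpha=\beta=1$ they become Legendre's modular equation of degree three, $(xy)^{1/4}+((1-x)(1-y))^{1/4}=1$; see \cite[Chapter 4]{BB}.

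The ramification and the rational points are found in section three by direct computation. The more delicate point is irreducibility, since an unramified tower has no totally ramified place with which to prove it. In section four the Galois group of the tower is embedded in $\PGL_2(\F_r[[\eps]])$, using Lang's theorem and an identity between involutions of the conics in a pencil. This identity is a form of Desargues' involution theorem, and it is the one underlying the Yang--Baxter maps of Adler, Bobenko and Suris \cite{ABS}. Irreducibility then follows by a variant of Tutte's argument on arc-transitive graphs \cite{Tu}, which was applied to correspondences of curves by Krishnamoorthy \cite{Kr}. In section five the tower is compared with the modular ones.

\medskip
\noindent\textbf{Scope.} There is a fourth family of modular curves, the moduli of $\mathcal{D}$-elliptic sheaves of Laumon, Rapoport and Stuhler \cite{LRS}, and Papikian \cite{Pa} proved that these curves are also asymptotically optimal. The author expects that the curves $C_n$ are commensurable with reductions of such curves. This is neither proven nor used here. What is disproved is the conjecture as it was posed, for the three families above. No claim is made against a version enlarged to include $\mathcal{D}$-elliptic sheaves.

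\section{Background material}

The first two subsections fix the meaning of the words recursive and modular. The third states the results from group theory that will be needed.

Throughout, $r\geq 4$ is a power of a prime $p$, $q=r^2$, $k$ is an algebraic closure of $\F_q$, and $\Omega$ is an algebraic closure of the rational function field $k(x_0)$.

\subsection{Towers of curves}

\begin{df} A tower over $\F_q$ is a sequence $\cdots \to C_2 \to C_1$ of finite separable morphisms of smooth projective geometrically irreducible curves with $g(C_n) \to \infty$. It is optimal if $\#C_n(\F_q)/g(C_n) \to r-1$.
\end{df}

\begin{thm}\label{dv}\cite{DV} Every tower over $\F_q$ satisfies $\limsup \#C_n(\F_q)/g(C_n) \leq r-1$.
\end{thm}

Two definitions of a recursive tower are in use. The tower of this paper satisfies both.
\begin{enumerate}
\item[(R1)] There is a morphism $(\pi_1,\pi_2): C_2 \to C_1 \times C_1$, birational onto its image, such that $C_{n+1}$ is the normalization of the $n$-fold fiber product $C_2 \times_{\pi_2,\pi_1} \cdots \times_{\pi_2,\pi_1} C_2$.
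\item[(R2)] The function fields have the form $\F_q(x_0,\ldots,x_n)$, where $\Phi(x_{i-1},x_i)=0$ for all $i$ and one fixed absolutely irreducible polynomial $\Phi$.
\end{enumerate}

\begin{df}\label{comm} Let $(C_n)$ and $(C_n')$ be towers, and put $L=\bigcup k(C_n)$ and $L'=\bigcup k(C_n')$. The towers are commensurable if $L$ and $L'$ can be embedded in $\Omega$ over $k$ in such a way that $EL=EL'$ for some field $E\subset \Omega$ which is finite over both $k(C_1)$ and $k(C_1')$.
\end{df}

The field $E$ may always be enlarged by a finite extension. Discarding finitely many steps of a tower, pulling it back along a fixed covering, or dividing it by a fixed finite group gives a commensurable tower.

\subsection{Modular towers}

\begin{df} An elliptic or Shimura modular tower is given by a quaternion algebra $D$ over a totally real field $F$, split at exactly one real place, and a decreasing sequence of compact open subgroups of $(D \otimes \mathbb{A}_{F,f})^\times$. The case $D=M_2(\mathbb{Q})$ is allowed. A Drinfeld modular tower is given by the moduli of rank two Drinfeld $\mathcal{A}$-modules, for any coefficient ring $\mathcal{A}$, and a decreasing sequence of open subgroups of $\GL_2(\hat{\mathcal{A}})$. In each case one reduces the compactified moduli curves at a prime $\mathfrak{p}$ of good reduction, prime to the levels, and chooses compatible geometric components.
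\end{df}

Atkin--Lehner quotients of such towers, and the normalized Drinfeld towers of \cite{El2}, are commensurable with these. Only the following two standard properties are used.

\begin{enumerate}
\item[(M1)] The function fields of an elliptic or Shimura modular tower lie in a Galois extension of the first one whose group is a quotient of a closed subgroup of $\prod_v K_v$. Here $v$ runs over the finite places of $F$ and $K_v \subset D_v^\times$ is compact. This expresses the action of the level group on the integral models (\cite{KM}, \cite{Ca}).
\item[(M2)] Let $\hat{\mathcal{A}}^{\mathfrak p}$ be the completion of $\mathcal A$ away from $\mathfrak p$. Over a geometric component of a Drinfeld modular curve of nontrivial principal level, the curves of all higher levels prime to $\mathfrak p$ form a Galois extension whose group is open in $\SL_2(\hat{\mathcal{A}}^{\mathfrak p})$. Its upper and its lower unipotent subgroup are each contained in the inertia group of a cusp (\cite{Dr}, \cite{Ge}).
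\end{enumerate}

\subsection{Theorems from group theory}

Put $R=\F_r[[\eps]]$ and $R_n=R/\eps^n$. The symbol $\sigma$ denotes the map on power series in $\eps$ which raises the coefficients to the $r$-th power and fixes $\eps$.

\begin{thm}\label{lang}\cite{La} (Lang) If $\mathbf{G}$ is a connected algebraic group over $\F_r$ with Frobenius $\sigma$, then $z \mapsto \sigma(z)z^{-1}$ is a finite \'etale surjection $\mathbf G \to \mathbf G$, and it is a torsor under right multiplication by $\mathbf{G}(\F_r)$.
\end{thm}

This will be applied to the Weil restriction of $\GL_2$ from $R_n$ to $\F_r$.

\begin{thm}\label{dickson}\cite[II.8.27]{Hu} (Consequence of Dickson's classification) Let $r \geq 4$ and let $T \subset \PGL_2(\F_r)$ be cyclic of order $r+1$. The subgroups containing $T$ are $T$, its dihedral normalizer, and $\PGL_2(\F_r)$.
\end{thm}

\begin{thm}\label{rank}\cite[Chapters 3 and 8]{DDMS} Let $P$ be a pro-$p$ group which is a quotient of a closed subgroup of a compact $p$-adic Lie group. There is a constant $d$ such that, for all $j\geq 1$, the closed subgroup generated by the $p^j$-th powers has index at most $p^{dj}$ in $P$.
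\end{thm}

\section{The tower attached to $\alpha$ and $\beta$}

From now on $\alpha,\beta \in \F_r \setminus \{0,1\}$ are distinct. Put
$$b=\frac{1-\beta}{\alpha-\beta}, \qquad a=\alpha b, \qquad \Sigma=\{0,1,\infty,a\}.$$
Then $1-b=(\alpha-1)/(\alpha-\beta)$ and $1-a=\beta(1-b)$. Hence $0,1,a,b$ are four distinct elements of $\F_r$.

\subsection{The first step: a hyperelliptic curve of genus $r$}

Consider the polynomial
\begin{align*}
H(x;u,v)&=x(x-1)-\alpha(x-1)uv+\beta x(u-1)(v-1)\\
&=A(x)\,uv+B(x)\,(u+v)+C(x),
\end{align*}
where $A(x)=(\beta-\alpha)x+\alpha$, $B(x)=-\beta x$ and $C(x)=x(x-1+\beta)$. Expanding gives
\begin{equation}\label{disc}
\Delta(x):=B(x)^2-A(x)C(x)=(\alpha-\beta)\,x(x-1)(x-a).
\end{equation}

\begin{df} Let $Y \subset \PP^1 \times \PP^1$ be the curve of bidegree $(2,r+1)$ in the coordinates $(x,u)$ defined by $H(x;u,u^r)=0$.
\end{df}

\begin{lem}\label{Ylem} The curve $Y$ is smooth and geometrically irreducible of genus $r$. The map $x: Y \to \PP^1$ has degree $r+1$, is \'etale outside $\Sigma$, and is totally ramified at the points $(0,0)$, $(1,1)$, $(\infty,\infty)$ and $(a,b)$. The map $u: Y \to \PP^1$ is separable of degree two.
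\end{lem}
\begin{proof}
Fix a value of $x$ outside $\Sigma$. The equation of the fiber is $u(Au^r+B)+(Bu^r+C)=0$, and its derivative is $Au^r+B$. At a finite multiple root both brackets vanish. At a multiple root $u=\infty$ one has $A=B=0$. In either case $\Delta=0$, contrary to (\ref{disc}). So the fiber consists of $r+1$ distinct points.

Over the finite points of $\Sigma$ one has
$$H(0;u,v)=\alpha uv,\quad H(1;u,v)=\beta(u-1)(v-1),\quad H(a;u,v)=\alpha\beta(u-b)(v-b).$$
Since $0,1,b \in \F_r$, each of these fibers of $Y$ is a single point. At these three points $\partial H/\partial x$ takes the values $\beta-1$, $1-\alpha$ and $a-b$, the last because $H(x;b,b)=(x-a)(x-b)$. All are nonzero. In the coordinates $s=1/x$ and $t=1/u$ the equation is
$$(1-s)t^{r+1}-\alpha s(1-s)+\beta s(1-t)^{r+1}=0.$$
The fiber $s=0$ is the single point $t=0$, and the derivative in $s$ there is $\beta-\alpha \neq 0$.

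Thus $Y$ is smooth and finite over the $x$-line. It is geometrically connected because some fiber is a single point, and its genus is $(2-1)(r+1-1)=r$. The map $u$ is separable because $\partial H/\partial x$ does not vanish identically on $Y$.
\end{proof}

Let $w$ be the involution of $Y$ over the $u$-line and put $y=x\circ w$. Then $H(X;u,u^r)=(X-x)(X-y)$. A monic quadratic polynomial is determined by its values at $0$ and $1$, so this identity is equivalent to
\begin{equation}\label{onestep}
xy=\alpha u^{r+1}, \qquad (1-x)(1-y)=\beta(1-u)^{r+1}.
\end{equation}

\begin{lem}\label{birat} The function field of $Y$ over $\F_r$ is $\F_r(x,y)$.
\end{lem}
\begin{proof} By (\ref{onestep}) this field contains $u^{r+1}$ and $u^r+u$. The degree of $\F_r(u)$ over $\F_r(u^{r+1},u^r+u)$ divides both $r+1$ and $r$, so the field contains $u$.
\end{proof}

\begin{lem}\label{Slem} Let $S \subset Y(k)$ be the preimage of $\PP^1(\F_r)$ under $x$. Then $\#S=(r-1)^2$, $S \subset Y(\F_q)$ and $w(S)=S$.
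\end{lem}
\begin{proof}
By \ref{Ylem}, $\#S=(r-3)(r+1)+4=(r-1)^2$, and the four points over $\Sigma$ are rational over $\F_r$. Put
$$m(x)=\begin{pmatrix} -B(x) & -C(x) \\ A(x) & B(x)\end{pmatrix}, \qquad \text{so that } m(x)^2=\Delta(x).$$
For $x \notin \Sigma$ the equation of $Y$ says that the M\"obius transformation $m(x)$ sends $u$ to $u^r$. If $x \in \F_r$, then $m(x)$ commutes with the $r$-th power map, and so $u^q=m(x)^2\cdot u=u$. Hence $S \subset Y(\F_q)$.

Since $H$ is symmetric in $u$ and $v$, for $u \in \PP^1(\F_q)$ the binary quadratic form $H(\,\cdot\,;u,u^r)$ is defined over $\F_r$. If one of its roots lies in $\PP^1(\F_r)$, then so does the other. Therefore $w(S)=S$.
\end{proof}

\subsection{The higher steps}

\begin{df} Let $Z$ be the normalization of the union of the components of $Y \times_{x,\PP^1,x} Y$ other than the diagonal. Let $\pi_1=w\circ \mathrm{pr}_1$ and $\pi_2=\mathrm{pr}_2$, as maps $Z \to Y$. Put $C_1=Y$ and
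$$C_{n+1}=Z \times_{\pi_2,\pi_1} \cdots \times_{\pi_2,\pi_1} Z \qquad (n \text{ factors}).$$
\end{df}

\begin{pro}\label{etale} The map $C_{n+1} \to C_n$ is finite \'etale of degree $r$. Every point of $C_n(k)$ lying over $S\subset C_1(k)$ is rational over $\F_q$.
\end{pro}
\begin{proof}
First consider $\mathrm{pr}_1: Z \to Y$. Away from $x^{-1}(\Sigma)$ it is \'etale of degree $r$, and its fiber over $P$ consists of the pairs $(P,P')$ with $x(P')=x(P)$ and $P' \neq P$. If $P\in S$, these pairs are rational by \ref{Slem}.

Now let $P$ lie over $\Sigma$. The ramification at $P$ is total and tame. By Hensel's lemma the completed local ring is $\F_q[[\tau]]$, where $\tau^{r+1}$ is a local parameter on the $x$-line. The fiber product is formally given by $\tau_2^{r+1}=\tau_1^{r+1}$, so its branches other than the diagonal are $\tau_2=\zeta\tau_1$ with $\zeta^{r+1}=1$ and $\zeta \neq 1$. Each of them is \'etale over $Y$. Each is defined over $\F_q$, because $r+1$ divides $q-1$.

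So $\mathrm{pr}_1$ is \'etale and completely split over $S$. Since $w(S)=S$, the same holds for $\pi_1$. Moreover $x\circ \pi_2=x\circ w\circ\pi_1$, so $\pi_2$ maps $\pi_1^{-1}(S)$ into $S$. The map $C_{n+1} \to C_n$ is a base change of $\pi_1$, and both statements follow by induction.
\end{proof}

It remains to prove that $C_n$ is geometrically connected. This is a question about its generic points.

\begin{df} A chain of length $n$ is a sequence $(P_1,\ldots,P_n)$ of points of $Y(\Omega)\setminus Y(k)$ with
$$x(P_{i+1})=y(P_i), \qquad P_{i+1} \neq w(P_i) \qquad (1 \leq i <n).$$
Write $u_i=u(P_i)$ and $x_i=y(P_i)$. Let $\mathcal{C}_n$ be the set of chains with $x(P_1)=x_0$.
\end{df}

The set $\mathcal C_n$ is the geometric generic fiber of $C_n \to \PP^1$, and it has $(r+1)r^{n-1}$ elements. The points $P_{i+1}$ and $w(P_i)$ have the same $x$-coordinate, so the inequality in the definition means that $u_{i+1}\neq u_i$. By \ref{birat} it is also equivalent to $x_{i+1} \neq x_{i-1}$. Together with (\ref{onestep}), this identifies $C_n$ with the curve (\ref{rec}).

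\section{The Galois group of the tower}

In this section the matrix $m(x)$ is deformed to a matrix over $\F_r[[\eps]]$, and chains are identified with lines which are stable under the corresponding Frobenius structure.

\subsection{A pencil of conics}

Let $V$ be the space of $2\times2$ matrices of trace zero over $\F_r$, written as $\left(\begin{smallmatrix} -B & -C\\ A & B\end{smallmatrix}\right)$. Put $Q_0=B^2-AC$. For matrices $X,X'$ of trace zero over any $\F_r$-algebra,
\begin{equation}\label{cliff}
X^2=Q_0(X)=-\det X, \qquad \tr(XX')=Q_0(X+X')-Q_0(X)-Q_0(X').
\end{equation}
The smooth conic $Q_0=0$ is parametrized by
$$\nu(u)=\begin{pmatrix} u & -u^2\\ 1 & -u\end{pmatrix}.$$
The kernel and the image of $\nu(u)$ are both spanned by the column vector $(u,1)$.

The polynomials $A(x),B(x),C(x)$ form a basis of the polynomials of degree at most two. So there are linear forms $l_0,l_1,l_2$ on $V$ with $l_i(m(x))=x^i$, and $m(x)$ parametrizes the smooth conic $Q_1=0$, where $Q_1=l_0l_2-l_1^2$. The two conics are distinct, since $Q_0(m(x))=\Delta(x)$ is not zero. In particular $Q_1(\nu(u))$ is a nonzero polynomial in $u$.

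\begin{lem}\label{theta} There are $\theta \in \GL(V\otimes R)$ and $c \in R^\times$, both congruent to $1$ modulo $\eps$, such that $Q_0\circ\theta=c\,(Q_0+\eps Q_1)$.
\end{lem}
\begin{proof}
Every quadratic form on $V$ can be written as $-lC-l'A+\gamma Q_0$ with $l,l'$ linear and $\gamma\in\F_r$, also in characteristic two. An error of order $\eps^j$ with $j \geq 1$ can therefore be corrected modulo $\eps^{j+1}$ by the substitution $A \mapsto A+\eps^jl$, $C \mapsto C+\eps^jl'$ and by multiplying $c$ by $1-\gamma\eps^j$. Start from $\theta=1$ and $c=1$ and pass to the limit.
\end{proof}

For $x,u \in \Omega$ put $M(x)=\theta(m(x))$ and $N(u)=\theta(\nu(u))$. These are matrices of trace zero over $\Omega[[\eps]]$. They satisfy $\sigma(M(x))=M(x^r)$, $\sigma(N(u))=N(u^r)$ and
\begin{equation}\label{squares}
M(x)^2=c\,\Delta(x), \qquad N(u)^2=c\,\eps\, Q_1(\nu(u)).
\end{equation}
If $x,u\notin k$, then $M(x)$ is invertible and $\det N(u)$ is $\eps$ times a unit.

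\begin{lem}\label{lax} Let $x,y,u$ be the coordinates of a point of $Y(\Omega)\setminus Y(k)$. There is $\kappa \in \Omega^\times$ with
$$M(y)\,N(u)=\kappa\, \sigma(N(u))\,M(x).$$
\end{lem}
\begin{proof}
Put $v=u^r$. The linear form $Auv+B(u+v)+C$ on $V\otimes\Omega$ vanishes at $\nu(u)$, $\nu(v)$, $m(x)$ and $m(y)$. Its kernel is spanned by $\nu(u)$ and $\nu(v)$, so
$$m(x)=\lambda\,\nu(u)+\mu\,\nu(v), \qquad m(y)=\lambda'\nu(u)+\mu'\nu(v).$$
The four coefficients are nonzero, because $m(x)$ and $m(y)$ are invertible. Write
$$Q_1(T\nu(u)+\nu(v))=e_uT^2+eT+e_v,$$
where $e_u=Q_1(\nu(u))$ and $e_v=Q_1(\nu(v))$ are nonzero. The ratios $\lambda/\mu$ and $\lambda'/\mu'$ are roots of this polynomial, and they are distinct because $x \neq y$. Hence $\lambda\lambda'e_u=\mu\mu'e_v$. Applying $\theta$ and using (\ref{squares}),
\begin{align*}
M(y)N(u)&=\mu'\,N(v)N(u)+c\,\eps\,\lambda' e_u,\\
N(v)M(x)&=\lambda\,N(v)N(u)+c\,\eps\,\mu\, e_v.
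\end{align*}
The first line is $\mu'/\lambda$ times the second.
\end{proof}

\subsection{Chains and Frobenius-stable lines}

Let $U=\PP^1\setminus\Sigma$, as a curve over $\F_q$. By \ref{lang}, the equation $\sigma(z)=M(x)z$ for an invertible matrix $z$ defines modulo $\eps^n$ a finite \'etale $\GL_2(R_n)$-torsor over $U$. Choose a solution $z\in\GL_2(\Omega[[\eps]])$ at $x=x_0$. The rule $\gamma(z)=z\rho(\gamma)$ defines a continuous homomorphism
$$\rho: \Aut(\Omega/\F_q(x_0)) \to \GL_2(R),$$
which is unramified on $U$. Let $G \subset \PGL_2(R)$ be the image of $\Aut(\Omega/k(x_0))$.

\begin{pro}\label{lines} There are bijections $\mathcal C_n \to \PP^1(R_n)$, compatible with truncation, under which $\Aut(\Omega/\F_q(x_0))$ acts through $\rho$.
\end{pro}
\begin{proof}
Put $\Lambda=\Omega[[\eps]]^2$, and call a free direct summand of rank one of $\Lambda/\eps^n\Lambda$ a line. The map $\ell \mapsto z^{-1}\ell$ identifies the set of lines with $M(x_0)\ell=\sigma(\ell)$ with the set of lines fixed by $\sigma$, which is $\PP^1(R_n)$. It carries the Galois action to the action through $\rho$. So it suffices to match chains with such lines.

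To a chain in $\mathcal C_n$ attach the matrix $h=N(u_n)\cdots N(u_1)$. Its determinant is $\eps^n$ times a unit. Its reduction $\nu(u_n)\cdots\nu(u_1)$ is nonzero, because consecutive $u_i$ are distinct. So $h$ has elementary divisors $1$ and $\eps^n$, and
$$\ell=\ker(h \bmod \eps^n)=\eps^nh^{-1}\Lambda/\eps^n\Lambda$$
is a line. Applying \ref{lax} $n$ times gives $M(x_n)h=\kappa\,\sigma(h)M(x_0)$ with $\kappa\in\Omega^\times$. Taking kernels modulo $\eps^n$ shows that $M(x_0)\ell=\sigma(\ell)$.

This construction is Galois equivariant. It is compatible with truncation, since the lattice $\eps^nh^{-1}\Lambda$ decreases when the chain is extended. It is also injective. Indeed, $\ell$ modulo $\eps$ is the kernel of $\nu(u_1)$, which determines $P_1$. Applying $\eps^{-1}N(u_1)$ to the lattice $\eps^nh^{-1}\Lambda$ then gives the lattice attached to $(P_2,\ldots,P_n)$, and one continues by induction. Both $\mathcal C_n$ and $\PP^1(R_n)$ have $(r+1)r^{n-1}$ elements, so the map is bijective.
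\end{proof}

\begin{lem}\label{infinite} The group $G$ is infinite.
\end{lem}
\begin{proof}
Let $\xi\in U(\F_q)$ and let $z_\xi$ be a solution at $x=\xi$. Then $\sigma^2(z_\xi)=M(\xi^r)M(\xi)z_\xi$. So the image under $\rho$ of a Frobenius element at $\xi$ is conjugate over $k[[\eps]]$ to $M(\xi^r)M(\xi)$.

For $\xi=b$ this matrix is scalar. A Frobenius element at $b$ maps to a topological generator of $\Aut(k/\F_q)$, so the whole image of $\rho$ in $\PGL_2(R)$ equals $G$.

Now take $\xi\in\F_q\setminus\F_r$. By (\ref{cliff}), \ref{theta} and the definition of $Q_1$, the matrix $M(\xi^r)M(\xi)$ satisfies
$$\frac{\tr^2}{\det}=\frac{\left(\tr(m(\xi^r)m(\xi))+\eps\,(\xi^r-\xi)^2\right)^2}{\Delta(\xi^r)\Delta(\xi)}.$$
This is a nonconstant polynomial in $\eps$. For an element of finite order in $\PGL_2$, the quantity $\tr^2/\det$ is algebraic over $\F_p$. So $G$ contains an element of infinite order.
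\end{proof}

\begin{lem}\label{residual} The reduction map $G \to \PGL_2(\F_r)$ is surjective.
\end{lem}
\begin{proof}
By \ref{lines} the image is the geometric monodromy group of $x: Y\to\PP^1$. It is generated by its nontrivial inertia subgroups, which are cyclic of order $r+1$. A dihedral group of order $2(r+1)$ has only one such subgroup. So by \ref{dickson} the image is either $\PGL_2(\F_r)$ or cyclic of order $r+1$.

In the second case $x$ is a Galois covering over $k$, and its group fixes the four ramification points. Since $Y$ has genus at least two, its hyperelliptic pencil is unique, and the group acts on the $u$-line. It fixes $u=0,1,\infty$, so it acts trivially there. Its order is then at most two, a contradiction.
\end{proof}

\subsection{Irreducibility}

\begin{pro}\label{trans} The group $G$ acts transitively on $\mathcal C_n$ for all $n \geq 1$.
\end{pro}
\begin{proof}
This holds for $n=1$. Suppose that it holds for $n=j$ and fails for $n=j+1$. Since $\Aut(\Omega/k)$ is transitive on $\Omega\setminus k$, it is then transitive on all chains of length $j$, but not on all chains of length $j+1$.

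Let $(P_1,\ldots,P_j)$ be any chain. Let $\Gamma'\subset\Gamma$ be the stabilizers in $\Aut(\Omega/k)$ of the chain and of its last term. There are $r^{j-1}$ chains of length $j$ ending in $P_j$, so $[\Gamma:\Gamma']=r^{j-1}$. The possible next terms are the $r$ points other than $w(P_j)$ in the fiber of $x$ through $w(P_j)$. By \ref{residual}, $\Gamma$ acts on them as the stabilizer of a point in $\PGL_2(\F_r)$, which is the affine group $\F_r\rtimes\F_r^\times$.

The image of $\Gamma'$ in the affine group has index a power of $p$, so it maps onto $\F_r^\times$. Its intersection with the translations is therefore stable under $\F_r^\times$, and is either $0$ or $\F_r$. The second case would give transitivity on chains of length $j+1$. The following has thus been shown.
\begin{enumerate}
\item[$(*)$] The stabilizer of any chain of length $j$ acts on the possible next terms through a group of order prime to $p$.
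\end{enumerate}

By \ref{infinite} there is an element $g\neq 1$ of $G$ with $g\equiv 1 \bmod \eps^j$. It acts trivially on $\mathcal C_j$, and it acts on every $\mathcal C_n$ with order a power of $p$. Suppose that $g$ acts trivially on $\mathcal C_n$ for some $n\geq j$. Applying $(*)$ to the last $j$ terms of each chain in $\mathcal C_n$ shows that $g$ acts trivially on $\mathcal C_{n+1}$. By induction and \ref{lines}, $g$ acts trivially on $\PP^1(R)$. So $g=1$, a contradiction.
\end{proof}

\begin{thm}\label{mainthm}(Main Theorem) The curves $C_n$ are geometrically irreducible, the maps $C_{n+1}\to C_n$ are \'etale of degree $r$, and
$$g(C_n)-1=(r-1)r^{n-1}, \qquad \#C_n(\F_q)\geq (r-1)\,(g(C_n)-1).$$
They form an optimal tower over $\F_q$ which satisfies both (R1) and (R2).
\end{thm}
\begin{proof}
By \ref{etale}, $C_n$ is \'etale of degree $r^{n-1}$ over $Y$. It is geometrically irreducible by \ref{trans}, and the Riemann--Hurwitz formula gives its genus. The points over $S$ supply $(r-1)^2r^{n-1}$ rational points, so the tower is optimal by \ref{dv}. Property (R1) holds by construction. Property (R2) follows from \ref{birat}, with $\Phi$ the irreducible relation between $x$ and $y$ on $Y$.
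\end{proof}

\begin{rem} The polynomial $\Phi$ has degree $r+1$ in each variable. As with the classical modular polynomials, from the second step on $\Phi(x_n,X)$ has the root $X=x_{n-1}$. The theorem says that the remaining factor is irreducible.
\end{rem}

\section{Applications to the modularity conjecture}

The Drinfeld modular towers will be excluded by their ramification, and the other two families by their Galois groups. The second subsection gives a counterexample under a more restrictive definition of a recursive tower.

\subsection{Comparison with modular towers}

Let $G_1$ be the kernel of $G\to\PGL_2(\F_r)$. It is an open normal pro-$p$ subgroup of $G$.

\begin{lem}\label{nosolv} Let $P\subset G_1$ be an open normal subgroup of $G$. Then $P$ has no nontrivial solvable normal subgroup.
\end{lem}
\begin{proof}
Such a subgroup has finitely many conjugates under $G$. Their product is solvable and normal in $G$, and the last nontrivial term $W$ of its derived series is an abelian normal subgroup of $G$ contained in $P$.

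Let $G$ act on the projective line over an algebraic closure of $\F_r((\eps))$. Two commuting nontrivial M\"obius transformations have the same fixed points, unless $p$ is odd and both are involutions. This exception cannot occur in a pro-$p$ group. So the fixed set of $W$ consists of one or two points. It is preserved by $G$, which is therefore solvable. This contradicts \ref{residual}, since $r\geq4$.
\end{proof}

\begin{thm}\label{nonmod} The tower $(C_n)$ is not commensurable with any elliptic, Shimura or Drinfeld modular tower.
\end{thm}
\begin{proof}
Suppose that it is, and take $L$, $L'$ and $E$ as in \ref{comm}. Let $\tilde L$ be the Galois closure of $EL=EL'$ over $E$. It is everywhere unramified over $E$ by \ref{etale}. Let $G'$ be the image of $\Aut(\Omega/E)$ in $G$, which is an open subgroup. The field $L$ corresponds to a point of $\PP^1(R)$, and by \ref{trans} the orbit of this point under $G'$ is infinite. So $G'$ acts faithfully on the orbit, and the Galois group of $\tilde L/E$ is the infinite group $G'$.

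\medskip
\noindent\textit{Drinfeld modular towers.} Enlarge $E$ so that it contains the function field of a nontrivial principal level. By (M2), $G'$ is a quotient of an open subgroup of $\SL_2(\hat{\mathcal A}^{\mathfrak p})$. Since $\tilde L/E$ is unramified, the kernel contains all upper and lower unipotent matrices whose off-diagonal entry lies in some open ideal $\mathfrak n$.

These matrices topologically generate an open subgroup. Indeed, at a prime not dividing $\mathfrak n$ they generate the whole local factor. At a prime dividing $\mathfrak n$ they generate a group containing the principal congruence subgroup of level $\mathfrak n^2$, by the identity
$$\begin{pmatrix}1&s\\0&1\end{pmatrix}\begin{pmatrix}1&0\\t&1\end{pmatrix}=\begin{pmatrix}1&0\\t/\delta&1\end{pmatrix}\begin{pmatrix}\delta&0\\0&1/\delta\end{pmatrix}\begin{pmatrix}1&s/\delta\\0&1\end{pmatrix}, \qquad \delta=1+st.$$
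So $G'$ is finite, a contradiction.

\medskip
\noindent\textit{Elliptic and Shimura modular towers.} Choose an open normal subgroup $P$ of $G$ inside $G'\cap G_1$. By (M1), $P$ is a quotient of a closed subgroup $\tilde P\subset\prod_vK_v$. Passing to a Sylow subgroup, one may assume that $\tilde P$ is pro-$p$.

If $v\nmid p$, the image of $\tilde P$ in $K_v$ is a finite $p$-group, because $K_v$ has an open subgroup of order prime to $p$. A finite $p$-subgroup of $\GL_2(\overline{F_v})$ is monomial, hence metabelian. So the kernel of $\tilde P\to\prod_{v\mid p}K_v$ is metabelian, and by \ref{nosolv} it has trivial image in $P$. Thus \ref{rank} applies to $P$.

Every element of $P$ is represented by a matrix $1+\eps X$, and $(1+\eps X)^{p^j}\equiv 1 \bmod \eps^{p^j}$. It follows that the image of $G$ in $\PGL_2(R_{p^j})$ has order at most $[G:P]\,p^{dj}$. By \ref{trans} this image acts transitively on a set with $(r+1)r^{p^j-1}$ elements. This is impossible for large $j$.
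\end{proof}

\begin{cor} Over every finite field of square order at least $16$ there is an optimal recursive tower which is not an elliptic, Shimura or Drinfeld modular tower.
\end{cor}

\subsection{An example with a rational base over $\F_{16}$}

Some authors require both that the first curve of a recursive tower be $\PP^1$ and that the defining polynomial stay irreducible at every step. The conjecture fails in this form as well.

\begin{thm} There is an optimal tower $(\overline C_n)$ over $\F_{16}$ which satisfies (R1), has $\overline C_1=\PP^1$, and is not commensurable with any elliptic, Shimura or Drinfeld modular tower.
\end{thm}
\begin{proof}
Let $r=4$. The conics $Q_0=0$ and $Q_1=0$ meet in the four rational points $m(x)$ with $x\in\Sigma$. These points are in general position, so the alternating group $A_4$ permutes them by projective transformations over $\F_4$. The pencil of conics through them has five members over $\F_4$, three of which are singular. Since $A_4$ has no subgroup of index two, it preserves each of the other two, which are $Q_0=0$ and $Q_1=0$.

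So $A_4$ acts faithfully on the $x$-line and on the $u$-line, over $\F_4$. For general $u$, the equation of $Y$ says that $m(x)$, $\nu(u)$ and $\nu(u^4)$ are collinear. Therefore $A_4$ acts on $Y$, commuting with $w$, and it acts diagonally on every $C_n$. Put $\overline C_n=C_n/A_4$.

A $3$-cycle fixes one of the four points of $Y$ over $\Sigma$. Hence the ramification divisor of $Y\to \overline C_1$ has degree at least $8$, and $6\geq 12\,(2g(\overline C_1)-2)+8$. So $\overline C_1=\PP^1$. Furthermore
$$\#\overline C_n(\F_{16})\geq \tfrac1{12}\#C_n(\F_{16}), \qquad g(\overline C_n)-1\leq\tfrac1{12}(g(C_n)-1).$$
The first inequality and the Weil bound give $g(\overline C_n)\to\infty$, and the two together show that the tower is optimal. It is commensurable with $(C_n)$, so \ref{nonmod} applies to it.

It remains to check (R1). Through either $\pi_1$ or $\pi_2$, the covering $C_2\to\overline C_2$ is generically the pull back of $C_1\to\overline C_1$. Hence $\overline C_{n+1}$ is birational to the $n$-fold fiber product of $\overline C_2$ along the induced maps $\overline\pi_1,\overline\pi_2$. These maps have degree four. By \ref{residual} the monodromy group of $\overline\pi_1$ contains the doubly transitive group $\F_4\rtimes\F_4^\times$, so $\overline\pi_1$ has no proper intermediate covering.

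Thus either $(\overline\pi_1,\overline\pi_2)$ is birational onto its image, or $\overline\pi_2=\phi\circ\overline\pi_1$ for some $\phi\in\PGL_2(k)$. In the second case each $\overline C_n$ would be a compositum of pull backs of $\overline \pi_1$ along powers of $\phi$. Since $\phi$ has finite order, the degree of $\overline C_n\to\overline C_1$ would be bounded, whereas it equals $4^{n-1}$.
\end{proof}

\end{document}
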